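# Solutions of the cutoff Boltzmann equation in a convex domain are smooth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Boltzmann equation with angular cutoff, for every potential $-3<\gamma\le1$, in a smooth uniformly convex domain with in-flow or diffuse boundary conditions. We prove that for smooth data every rapidly decaying, vacuum-free steady solution is $C^\infty$ in the interior. Its tangential derivatives of all orders are bounded up to the boundary, including the grazing set. No smallness is assumed. The same holds for time-dependent solutions with compatible data. The best previous result was $C^{1,\beta}$ regularity, for hard spheres near equilibrium.

## 1. Introduction

### The problem

Let $\Omega\subset\mathbb R^3$ be bounded, smooth and uniformly convex, with outer normal $n$. Fix $\rho\in C^\infty(\overline\Omega)$ such that $0<\rho\le1$ in $\Omega$, $\rho=0$ and $\nabla\rho\ne0$ on $\partial\Omega$, and $D^2\rho\le-c\,\mathrm{Id}$. Let $I=(-\infty,T)$ with $T\le\infty$. We study

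$$
\begin{aligned}
\partial_tF+v\cdot\nabla_xF&=Q(F,F)+G&&\text{in }I\times\Omega\times\mathbb R^3,\\
F&=g+M\,j[F]&&\text{for }x\in\partial\Omega,\ v\cdot n<0,
\end{aligned}\tag{1}
$$

where $j[F]=\int_{v\cdot n>0}F\,v\cdot n\,dv$. Steady solutions are included. The in-flow condition is $M=0$. Diffuse reflection is $g=0$ and $M=(2\pi T_w^2)^{-1}e^{-|v|^2/2T_w}$.

The collision operator is

$$
Q(f_1,f_2)=\int_{\mathbb R^3\times\mathbb S^2}|v-v_*|^\gamma b(\vartheta)\cos\vartheta\,\big[f_1(v')f_2(v_*')-f_1(v)f_2(v_*)\big]d\omega\,dv_*
=Q^+(f_1,f_2)-\nu[f_2]f_1 .
$$

Here $v'=v+((v_*-v)\cdot\omega)\omega$, $v_*'=v+v_*-v'$ and $\cos\vartheta=|v'-v|/|v_*-v|$. We assume $-3<\gamma\le1$ and $0\le b\in C^\infty([0,\pi/2])$, $b\not\equiv0$. Thus $\nu[f]=c_b|\cdot|^\gamma*f$. Hard spheres have $\gamma=1$ and $b=1$.

### Previous results

Steady solutions near equilibrium are constructed in [EGKM, DHWZ, WW, CHK2]. In convex domains the following regularity is known.

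- Guo [G] proved continuity away from the grazing set $\{x\in\partial\Omega,\ v\cdot n=0\}$. This fails in nonconvex domains [K].
- Guo, Kim, Tonon and Trescases [GKTT] proved weighted $C^1$ estimates for the time-dependent problem. They also showed that the second normal derivative need not exist at the boundary.
- For the linearized steady problem, I-K. Chen [Ch] proved Hölder continuity, and Chen, Hsia and Kawagoe [CHK1] bounded first derivatives.
- H. Chen and Kim [CK1] proved local $C^{1,\beta}$ estimates in $x$, for $\beta<1$, for steady hard-sphere solutions with nearly constant wall temperature. To my knowledge this is the highest regularity previously obtained. Regularity in $W^{1,p}$, $p<3$, is proved in [CK2, CHK2].
- For soft potentials and small $C^\beta$ in-flow data, Wu and Wang [WW] obtained the Hölder exponent $\min(\alpha,\beta)$ for any $\alpha<\min(1,3+\gamma)$.

Higher regularity has been thought unlikely. Chen and Kim suggest that the singularity of the second derivative propagates from the boundary into the domain [CK1, §1.2]. An and Lee describe the absence of high-order regularity for non-flat boundaries as "widely believed" [AL, §1.1]. We show that the singularity stays on the boundary.

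### Results

Write $\langle v\rangle=(1+|v|^2)^{1/2}$. A function *decays rapidly* if it is $O(\langle v\rangle^{-m})$ for every $m$, uniformly in the other variables.

The data $\mathcal D=(g,M,G)$ are *of class* $s_*\in(0,\infty]$ if they decay rapidly and have finite $C^s$ norms for all $s<s_*$. Here $g$ and $M$ are defined on $I\times\partial\Omega\times\mathbb R^3$, and $G$ on $I\times\mathbb R^3\times\mathbb R^3$. Solutions are understood in the mild sense: Duhamel's formula (14) holds almost everywhere.

Cover a neighbourhood of $\partial\Omega$ by finitely many *boundary charts* $(\rho,y)$, with $y\in\mathbb R^2$. In each chart choose a smooth rotation $O(x)$ with $Oe_3=\nabla\rho/|\nabla\rho|$. Write $v=O(x)w$, with $w=(w_\parallel,w_\perp)\in\mathbb R^2\times\mathbb R$. With $\wedge$ denoting the minimum, define

$$
\begin{gathered}
e_\parallel(r)=r(\rho+r\wedge1),\qquad e_\perp(r)=r(\rho+r\wedge\sqrt\rho),\\
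a_i(w)=|w_i|+e_i(|w|)+\rho^2,\qquad i\in\{\parallel,\perp\}.
\end{gathered}\tag{2}
$$

**Theorem 1.** *Let $\mathcal D$ be of class $s_*$. Let $F$ be a rapidly decaying solution of (1) such that*

$$
\nu[F](t,x,v)\ge2c_0>0\qquad\text{for }|v|\le1. \tag{N}
$$

*Then $F\in C^s_{\rm loc}(I\times\Omega\times\mathbb R^3)$ and $j[F]\in C^s(I\times\partial\Omega)$ for every $s<s_*$. In each boundary chart, for every $m$ and every derivative of total order less than $s_*$,*

$$
\big|\partial_{t,y}^\alpha(\rho\partial_\rho)^l\partial_{w_\parallel}^\beta\partial_{w_\perp}^kF\big|\le C\langle w\rangle^{-m}a_\parallel^{-|\beta|}a_\perp^{-k}. \tag{3}
$$

*In particular, $F\in C^\infty(I\times\Omega\times\mathbb R^3)$ if $s_*=\infty$.*

For $F\ge0$, condition (N) follows from a positive lower bound on the density. In the standard steady problems it is automatic.

**Corollary 2.** *Let $F\ge0$, $F\not\equiv0$, be a rapidly decaying steady solution with $G=0$. Assume either diffuse reflection with any smooth wall temperature $T_w>0$, or in-flow with $g>0$ of class $\infty$. Then $F\in C^\infty(\Omega\times\mathbb R^3)$ and (3) holds to all orders. Every polynomial velocity moment of $F$ is smooth in $\Omega$, continuous on $\overline\Omega$, and has smooth boundary values.*

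**Corollary 3.** *Let $F_s$ be as in Corollary 2. Let $F$ be a rapidly decaying solution on $[0,T)$ with the same boundary data and $G=0$, satisfying (N) on $[0,T)$. Suppose $F(0)-F_s$ is smooth, Schwartz in $v$, and compactly supported in $x\in\Omega$. Then $F\in C^\infty([0,T)\times\Omega\times\mathbb R^3)$, and (3) holds uniformly in time.*

The solutions of [WW] are close to a Maxwellian and so satisfy (N). For our kernels, Theorem 1 gives them every Hölder exponent below $\beta$, and smoothness if the data are smooth. The threshold $3+\gamma$ is therefore not a feature of the solutions.

Theorem 1 is a regularity theorem. It does not assert existence for large data, and it does not cover specular reflection or the endpoint $s=s_*$.

### Method

Write the equation as a fixed point $U=\Phi(U)$. The scales (2) are chosen so that both collisions (§3) and transport (§4) preserve estimates of the form (3), to every order. We parametrize a characteristic by the fraction of its exit time. Its endpoint then stays on $\partial\Omega$ under differentiation, so no unweighted normal derivative of $Q$ occurs. In §5 we show that $\Phi^4$ gains a small amount of Hölder regularity from $L^\infty$. Analyticity of $\Phi$ and interpolation repeat this gain at every order (§6).

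Section 5 builds on the smoothing of $Q^+$ found by Lions [L], velocity averaging [GLPS], the iteration of Duhamel's formula as in [G], and a boundary change of variables used in [CK1]. The quantity in (16) is the kinetic distance of [G, GKTT]. Weighted estimates of all orders are classical for weakly singular integral equations [PV]. Tangential regularity is used for the hypoelliptic Fokker–Planck equation in [KW].

## 2. Function spaces

The letters $\kappa>0$ and $A$ denote small and large exponents that may change from line to line. For a function of $v$, put $|f|_m=\sup\langle v\rangle^m|f|$.

The functions $e_i$ are increasing and satisfy

$$
e_i(2r)\le4e_i(r),\qquad \rho r\le e_i(r)\le e_\parallel(r)\le2r. \tag{4}
$$

**Boxes.** Fix small constants $\rho_0$ and $c$. If $0<\rho(x)\le\rho_0$, the box at $(x,v)$ is the coordinate box in $(\rho,y,w)$ with half-sides $c(\rho,1,1,a_\parallel,a_\parallel,a_\perp)$. If $\rho(x)>\rho_0$, we use the *interior chart* $(x,v)$, with half-sides $c$ in $x$ and $c\langle v\rangle$ in $v$. Note that $a_i\sim\langle v\rangle$ when $\rho\sim1$.

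Within a box, $\rho$ and $|w|+\rho^2$ change by bounded factors. By (4), so do the $a_i$. The boxes therefore define a slowly varying metric. Such a metric has a partition of unity with bounded overlap, whose members have uniformly bounded derivatives in rescaled coordinates [H, Theorem 1.4.10].

Let $\Xi_{x,v}$ parametrize the box by $[-1,1]^6$, affinely in the chart. Define

$$
\|f\|_{s,m}=\sup_{x,v}\ \langle v\rangle^m\,\big\|f(t,\Xi_{x,v}(\zeta))\big\|_{C^s(I\times[-1,1]^6)} .
$$

The assertions about $F$ in Theorem 1 follow once $\|F\|_{s,m}<\infty$ for all $m$ and all $s<s_*$.

**Admissible germs.** Put

$$
r=|v|,\qquad p=v\cdot\nabla\rho(x),\qquad q=v\times\nabla\rho(x).
$$

A smooth map $\zeta\mapsto z=(t,x,v)$, defined near $\zeta=0$, is *admissible* if at $\zeta=0$, for all $|\beta|\ge1$,

$$
\begin{gathered}
|\partial^\beta(t,x)|\le C_\beta,\qquad|\partial^\beta\rho|\le C_\beta\rho,\qquad|\partial^\beta v|\le C_\beta(r+\rho^2),\\
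|\partial^\beta q|\le C_\beta\big(|q|+e_\parallel(r)+\rho^2\big),\qquad
|\partial^\beta p|\le C_\beta\big(|p|+e_\perp(r)+\rho^2\big).
\end{gathered}\tag{5}
$$

It is *strictly admissible* if (5) holds with the three terms $\rho^2$ deleted.

In a boundary chart, $p=|\nabla\rho|w_\perp$ and $q=|\nabla\rho|\,O(w\times e_3)$. By Leibniz's rule, (5) is therefore equivalent to

$$
|\partial^\beta(t,y)|\lesssim1,\qquad|\partial^\beta\rho|\lesssim\rho,\qquad|\partial^\beta w_i|\lesssim a_i .
$$

In the interior chart, the last two conditions in (5) follow from the others. So admissibility means that the derivatives are bounded in box coordinates. In particular, different choices of charts give equivalent norms. For every admissible germ,

$$
|\partial^\beta(f\circ z)(0)|\lesssim\langle v\rangle^{-m}\|f\|_{|\beta|,m}, \tag{6}
$$

with a constant that depends polynomially on finitely many $C_\beta$.

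**Regular families.** A family $(f_h)$, defined for small $h>0$, is *regular* if

$$
\|f_h\|_{k,m}\le C_{k,m}h^{-k}\qquad\text{for all integers }k,m\ge0 .
$$

For functions on $I\times\partial\Omega$ and for data we use the same term, with ordinary derivatives.

**Lemma 4.**

(a) *If $f$ decays rapidly and $\|f\|_{s,0}<\infty$ with $s>0$, there is a regular family such that $\|f-f_h\|_{0,m}\lesssim h^{s'}$ for all $m$ and all $s'<s$.*

(b) *If $(d_h)$ is regular and $\|d_h\|_{\kappa,0}\lesssim h^a$ with $\kappa\ge0$ and $a>0$, then $\sum_{h=2^{-n}}\|d_h\|_{s,0}<\infty$ for all $s<a+\kappa$.*

*Both statements also hold for functions on $I\times\partial\Omega$ and for data.*

*Proof.* (a) Decompose $f$ by the partition of unity. Mollify each piece at scale $h$ in $(t,\zeta)$. Use a compactly supported kernel that samples only earlier times and whose moments of orders $1,\dots,\lceil s\rceil$ vanish. The sum $f_h$ is regular, and $\|f-f_h\|_{0,0}\lesssim h^s$. Interpolation with the rapid decay gives the weights.

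(b) We may assume $s>\kappa$. Write $s=(1-\theta)\kappa+\theta k$. Interpolation of Hölder norms gives

$$
\|d_h\|_{s,0}\lesssim h^{a(1-\theta)-k\theta}=h^{(1-\theta)(a+\kappa)-s}.
$$

The exponent is positive for large $k$. ∎

## 3. Collisions preserve regular families

With $v'=v+u$ and $v'_*=v+\eta$, Carleman's representation reads

$$
\begin{gathered}
Q^+(f_1,f_2)(v)=\iint\delta(u\cdot\eta)\,B(u,\eta)f_1(v')f_2(v'_*)\,du\,d\eta,\\
B=2(|u|^2+|\eta|^2)^{\frac{\gamma-1}2}\,b\big(\arctan(|\eta|/|u|)\big).
\end{gathered}\tag{7}
$$

The kernel satisfies

$$
|\partial_u^\alpha\partial_\eta^\beta B|\lesssim|u|^{-|\alpha|}|\eta|^{-|\beta|}(|u|+|\eta|)^{\gamma-1}.
$$

Conservation of energy gives $\langle v'\rangle^2\langle v_*'\rangle^2\ge1+|v|^2+|v_*|^2$. Hence, for $m\ge5$,

$$
|Q^+(f_1,f_2)|_{m-4}\lesssim|f_1|_m|f_2|_m,\qquad|\nu[f]|_{-1}\lesssim|f|_5. \tag{8}
$$

Fix $\rho\in(0,1]$. In this section we write $v$ for the chart variable $w$. Given $v$, set

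$$
\varepsilon=\rho+|v|\wedge1,\qquad \hat a_i(u)=|u_i|+\varepsilon|u|.
$$

Then

$$
a_i(v)\lesssim a_i(v+u)+\hat a_i(u). \tag{9}
$$

Indeed, $|v_i|\le|v_i'|+|u_i|$. If $|v'|\ge|v|/2$, then $e_i(|v|)\le4e_i(|v'|)$. Otherwise $e_i(|v|)\le\varepsilon|v|\le2\varepsilon|u|$.

The next lemma says that the constraint $u\cdot\eta=0$ is nondegenerate at these scales.

**Lemma 5.** *Let $u\cdot\eta=0$ with $u,\eta\ne0$. Put*

$$
\lambda_i=a_i(v')\wedge\hat a_i(u),\qquad\lambda_i^*=a_i(v_*')\wedge\hat a_i(\eta),\qquad W=\sum_i\big(\lambda_i|\eta_i|+\lambda_i^*|u_i|\big),
$$

$$
E_0=\sum_i|u_i||\eta_i|,\qquad E=E_0+\varepsilon|u||\eta| .
$$

*Then $W\gtrsim E/(1+|u|+|\eta|)$, with an absolute constant.*

*Proof.* We first show that $W\gtrsim E_0$. Orthogonality gives $E_0\le2|u_\parallel||\eta_\parallel|$. There is an index $i$ such that

$$
|u_i||\eta_i|\ge E_0/4\qquad\text{and}\qquad u_i\cdot\eta_i\le\tfrac12|u_i||\eta_i| .
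$$

Indeed, if $i=\parallel$ fails, then $u_\perp\eta_\perp<-\frac12|u_\parallel||\eta_\parallel|$, and $i=\perp$ works. For this index,

$$
|v_i'-v'_{*i}|=|u_i-\eta_i|\ge\tfrac12\max(|u_i|,|\eta_i|).
$$

So $\lambda_i\ge|u_i|/4$ or $\lambda_i^*\ge|\eta_i|/4$. In either case $W\gtrsim E_0$.

If $|u_\parallel|\ge|u|/2$ and $|\eta_\parallel|\ge|\eta|/2$, then $E\lesssim E_0$ and we are done. By symmetry we may assume $|u_\parallel|<|u|/2$. Then $|u_\perp|\ge|u|/2$. Orthogonality gives $|\eta_\perp|\le|\eta_\parallel|$, so $|\eta_\parallel|\ge|\eta|/2$. Put

$$
P=|\eta|\,a_\parallel(v')+|u|\,a_\perp(v_*').
$$

The terms $\lambda_\parallel|\eta_\parallel|$ and $\lambda_\perp^*|u_\perp|$ of $W$, together with $W\gtrsim E_0$, give

$$
W\gtrsim\min\big(\varepsilon|u||\eta|,\ P+E_0\big). \tag{10}
$$

Let $R=\max(|u|,|\eta|)$. Since $v_\parallel=v'_\parallel-u_\parallel$ and $v_\perp=v'_{*\perp}-\eta_\perp$,

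$$
|v||u||\eta|/R\le|\eta||v_\parallel|+|u||v_\perp|\le P+2E_0 .
$$

If $R\le2|v|$, this also gives $P+E_0\gtrsim\rho|u||\eta|$. If $R>2|v|$, then $|v'|\ge|u|/2$ or $|v_*'|\ge|\eta|/2$, and (4) gives $P\ge\rho|u||\eta|/2$. In both cases

$$
P+E_0\gtrsim(\rho+|v|/R)|u||\eta|\ge\varepsilon|u||\eta|/(1+R).
$$

With (10), this proves the lemma. ∎

**Proposition 6.** *If $(F_h)$ is regular, then $Q^+(F_h,F_h)$ is regular, and $\|\nu[F_h]\|_{k,-1}\lesssim h^{-k}$ for all $k$.*

*Proof.* Both operators commute with rotations. In a chart they therefore act on the velocity variable alone, and Leibniz's rule handles derivatives in $t,\rho,y$.

Write $a^\beta=a_\parallel^{\beta_1+\beta_2}a_\perp^{\beta_3}$. It suffices to prove the following uniformly in $\rho\in(0,1]$, the value $\rho=1$ covering the interior chart. If $f_1$ and $f_2$ satisfy

$$
a(v)^\beta|\partial^\beta f(v)|\lesssim h^{-|\beta|}\langle v\rangle^{-m}\qquad\text{for all }\beta,m, \tag{11}
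$$

then so does $Q^+(f_1,f_2)$, and $\nu[f_1]$ satisfies (11) with $m=-1$.

*Localization.* Fix the point $v_0$ at which we differentiate, and freeze $\varepsilon$ at its value there. The scales $\hat a_i$ are slowly varying on $\mathbb R^3\setminus\{0\}$, uniformly in $\varepsilon$. Let $\{\phi\}$ and $\{\psi\}$ be partitions of unity adapted to the scales $a_i$ and $\hat a_i$ respectively. Put $\Theta=u\cdot\eta$. Then (7) is a sum of integrals

$$
\mathcal I[H](v)=\iint\delta(\Theta)H\,du\,d\eta,\qquad
H=\phi(v')\psi(u)\,\phi^*(v_*')\psi^*(\eta)\,B\,f_1(v')f_2(v_*').
$$

We may differentiate the sum term by term. Indeed $a_i\ge\rho^2$, so for fixed $\rho$ the ordinary derivatives of the $\phi$ are uniformly bounded.

Consider one term. On its support the scales $a_i(v')$, $\hat a_i(u)$, $a_i(v_*')$ and $\hat a_i(\eta)$ are comparable to constants. Use these constants to define $\lambda_i$ and $\lambda_i^*$. Set $\theta_i=1$ if the constant for $a_i(v')$ is at most the constant for $\hat a_i(u)$, and $\theta_i=0$ otherwise. Define $\theta_i^*$ in the same way from $v_*'$ and $\eta$.

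For each coordinate $l$ in the block $i$, consider the constant vector fields

$$
V_l=a_i(v_0)\big(\partial_{v_l}-\theta_i\partial_{u_l}-\theta_i^*\partial_{\eta_l}\big),\qquad Y_l=\lambda_i\partial_{u_l},\qquad Y_{l+3}=\lambda_i^*\partial_{\eta_l}.
$$

The field $V_l$ fixes whichever of $v'_l$ and $u_l$ has the smaller scale. By (9), it moves the other by at most a constant times that variable's own scale. The same holds for $v_*'$ and $\eta$. Thus all nine fields move each of $v',u,v_*',\eta$ within its own scales.

Consequently, if $\mathcal Z$ is a product of $k$ of these fields, then at $v=v_0$ on the support of $H$,

$$
|\mathcal ZH|\lesssim h^{-k}(|u|+|\eta|)^{\gamma-1}\langle v'\rangle^{-m}\langle v_*'\rangle^{-m},\qquad
|\mathcal Z\Theta|\lesssim\sum_i\hat a_i(u)\hat a_i(\eta)\lesssim E. \tag{12}
$$

*Integration by parts.* Let $\widetilde W^2=\sum_{k=1}^6(Y_k\Theta)^2$. On the support of $H$ we have $\widetilde W>0$ and

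$$
\delta'(\Theta)=\widetilde W^{-2}\sum_k(Y_k\Theta)\,Y_k\delta(\Theta).
$$

Integrating $V_l(\delta(\Theta)H)$ in $(u,\eta)$ therefore gives

$$
a_i(v_0)\,\partial_{v_l}\mathcal I[H]=\mathcal I\Big[V_lH-\sum_kY_k\Big(\frac{V_l\Theta\;Y_k\Theta}{\widetilde W^2}H\Big)\Big]. \tag{13}
$$

Iterate (13) and then set $v=v_0$, where $\widetilde W\sim W$. By (12), every coefficient that appears is bounded by a power of $1+E/W$. By Lemma 5, on $\Theta=0$ it is bounded by a power of $1+|u|+|\eta|$. Summing over the partitions, which have bounded overlap, we get

$$
a^\beta|\partial^\beta Q^+(f_1,f_2)|\lesssim h^{-|\beta|}\iint\delta(\Theta)\,\frac{(|u|+|\eta|)^{\gamma-1}(1+|u|+|\eta|)^{A}}{\langle v'\rangle^{m}\langle v_*'\rangle^{m}}\,du\,d\eta ,
$$

where $A$ depends only on $\beta$. On $\Theta=0$ we have $|u|+|\eta|\lesssim|v'-v'_*|$. Since $m$ is arbitrary, (8) gives (11).

Finally, $\nu[f_1](v)=c_b\int|u|^\gamma f_1(v+u)\,du$. We use the partition $\phi(v')\psi(u)$ and the fields $a_i(v_0)(\partial_{v_l}-\theta_i\partial_{u_l})$. There is no constraint, and the bound follows directly from (9). ∎

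## 4. Transport preserves regular families

For $x\in\overline\Omega$ and $v\ne0$, let $t_b=\sup\{\tau\ge0:x-\tau v\in\overline\Omega\}$ and $x_b=x-t_bv$.

We treat the wall flux as a separate unknown. For a complex-valued pair $U=(F,j)$, define $\Phi(U;\mathcal D)=(F^\sharp,j^\sharp)$ by

$$
F^\sharp(t,x,v)=e^{-\Lambda(t_b)}(g+Mj)(t-t_b,x_b,v)+\int_0^{t_b}e^{-\Lambda(\tau)}S(t-\tau,x-\tau v,v)\,d\tau \tag{14}
$$

and $j^\sharp=j[F^\sharp]$. Here

$$
S=Q^+(F,F)+G,\qquad\Lambda(\tau)=\int_0^\tau\nu[F](t-\tau',x-\tau'v,v)\,d\tau'.
$$

A mild solution gives a fixed point $(F,j[F])$ of $\Phi$.

Suppose that $\operatorname{Re}\nu[F]\ge c_0$ for $|v|\le1$. For $|v|\ge1$ we have $t_b\lesssim1/|v|$ and $|\nu|\lesssim|v|$. Hence, for all $v$,

$$
|e^{-\Lambda(\tau)}|\lesssim e^{-c_0\tau},\qquad0\le\tau\le t_b. \tag{15}
$$

**Chords.** Put $\omega=v/r$. Let the chord through $x$ in direction $\omega$ have endpoints $x_\pm=x\pm\ell_\pm\omega$ and length $\ell=\ell_-+\ell_+$. Thus $\ell_-=rt_b$. The integral formula for second divided differences gives

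$$
\rho(x+\lambda\omega)=(\lambda+\ell_-)(\ell_+-\lambda)\,K(x_-,x_+,x+\lambda\omega,\omega).
$$

Here $K$ is an average of $-\frac12D^2\rho(\omega,\omega)$, so it is smooth and $K\sim1$.

On the chord, $\rho\lesssim\ell^2$ and $|\omega\cdot\nabla\rho|\lesssim\ell$. Within a small multiple of $\ell$ from the endpoints, $|\omega\cdot\nabla\rho|\gtrsim\ell$. Elsewhere $\rho\gtrsim\ell^2$. Therefore

$$
|p|/r+\sqrt\rho\sim\ell\qquad\text{at every point of the chord.} \tag{16}
$$

**Lemma 7.** *Let $z(\zeta)$ be strictly admissible with $v\ne0$. Assume that $x\in\Omega$, or that $x(\zeta)\in\partial\Omega$ for all $\zeta$ and $v\cdot n>0$. Then $|\partial^\beta t_b|\lesssim t_b$ and $|\partial^\beta x_b|\lesssim1$. For $0<\sigma<1$, the germ*

$$
z_\sigma=(t-\sigma t_b,\ x-\sigma t_bv,\ v)
$$

*is admissible with constants $O(1+\sigma t_b)$.*

*Proof.* Say that a positive function $f$ of $\zeta$ has *relative bounds* if $|\partial^\beta f|\lesssim f$ at $\zeta=0$ for all $\beta$. Sums, products and quotients preserve this property.

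By hypothesis, $r$ has relative bounds and $\omega$ has bounded derivatives. By (16), $|\partial^\beta\rho|\lesssim\ell^2$ and $|\partial^\beta(p/r)|\lesssim\ell$. The numbers $\lambda=\pm\ell_\pm$ solve

$$
\rho+\lambda p/r+\lambda^2\int_0^1(1-\theta)D^2\rho(x+\theta\lambda\omega)(\omega,\omega)\,d\theta=0 .
$$

Let $\ell_0$ be the value of $\ell$ at $\zeta=0$. Substitute $\lambda=\ell_0\tilde\lambda$ and divide by $\ell_0^2$. The resulting equation has bounded derivatives in $(\zeta,\tilde\lambda)$. By (16), its $\tilde\lambda$-derivative at either root has size comparable to 1. Implicit differentiation gives $|\partial^\beta\ell_\pm|\lesssim\ell$.

So the larger of $\ell_\pm$ has relative bounds. If $x\in\Omega$, the identity $\rho(x)=\ell_-\ell_+K$ shows that the smaller one does too. If $x\in\partial\Omega$, then $\ell_+\equiv0$. This proves the claims on $t_b=\ell_-/r$ and $x_b=x-\ell_-\omega$. It also gives the conditions on $t$, $x$ and $v$ in (5) for $z_\sigma$. Moreover,

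$$
\rho_\sigma=(1-\sigma)\ell_-(\ell_++\sigma\ell_-)K
$$

has relative bounds, uniformly in $\sigma$.

Put $\tau=\sigma t_b$ and $d=\sigma\ell_-$. Then $d=r\tau\lesssim(1+\tau)(r\wedge1)$ and $|\rho_\sigma-\rho|\lesssim d$. The differences $p_\sigma-p$ and $q_\sigma-q$ equal $rd$ times smooth functions of $(x,x_\sigma,\omega)$. They and all their derivatives are therefore $O(rd)$. It follows that

$$
\begin{aligned}
|\partial^\beta q_\sigma|&\lesssim(1+\tau)\big(|q_\sigma|+r(\rho_\sigma+r\wedge1)\big),\\
|\partial^\beta p_\sigma|&\lesssim(1+\tau)\big(|p_\sigma|+r(\rho_\sigma+r\wedge1)\big).
\end{aligned}
$$

The first is the required bound for $q_\sigma$. The second is the required bound for $p_\sigma$ when $r\le\sqrt{\rho_\sigma}$. When $r>\sqrt{\rho_\sigma}$, we use (16) instead:

$$
|\partial^\beta p_\sigma|\lesssim r\ell\sim|p_\sigma|+r\sqrt{\rho_\sigma}.\qquad∎
$$

A general admissible germ with $v\ne0$ becomes strictly admissible after the substitution $\zeta\mapsto\zeta/N$, where $N=\max(1,\rho/r)$ is evaluated at $\zeta=0$. Since $t_b\gtrsim\rho/r$, we have $N\lesssim1+t_b$. For every such germ, therefore,

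$$
|\partial^\beta t_b|+|\partial^\beta x_b|\lesssim(1+t_b)^{|\beta|+1}. \tag{17}
$$

**Proposition 8.** *Let $(U_h)$ and $(\mathcal D_h)$ be regular, with $\operatorname{Re}\nu[F_h]\ge c_0$ for $|v|\le1$. Then $\Phi(U_h;\mathcal D_h)$ is regular.*

*Proof.* Proposition 6 controls $S$ and $\nu$. We show that

$$
|\partial^\beta(F^\sharp\circ z)|\lesssim h^{-|\beta|}\langle v\rangle^{-m} \tag{18}
$$

along every admissible germ with $v\ne0$.

*Case $r\ge\rho$.* The germ is strictly admissible. Write the integral in (14) as

$$
t_b\int_0^1\exp\Big(-t_b\int_0^\sigma\nu(z_{\sigma'})\,d\sigma'\Big)S(z_\sigma)\,d\sigma .
$$

By Lemma 7, (6) and (15), its derivative of order $\beta$ is at most

$$
Ch^{-|\beta|}\langle v\rangle^{-m}\,t_b\int_0^1(1+\sigma t_b)^Ae^{-c_0\sigma t_b}\,d\sigma\lesssim h^{-|\beta|}\langle v\rangle^{-m}.
$$

The rapid decay of $S$ absorbs the powers of $\langle v\rangle$ that come from $\nu$. The boundary term is bounded in the same way, with the factor $(1+t_b)^Ae^{-c_0t_b}$.

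*Case $0<r<\rho$.* Here $N=\rho/r$. Insert $1=\chi(\tau/N)+(1-\chi(\tau/N))$ in the integral. Choose $\chi$ equal to 1 near 0, with support so small that $\rho(x-\tau v)\sim\rho(x)$ whenever $\chi(\tau/N)\ne0$.

For the boundary term and the part containing $1-\chi$, apply the previous argument to $z(\zeta/N)$. This costs a factor $N^{|\beta|}$. In those terms the elapsed time is at least $cN$, so the exponential absorbs this factor.

In the part containing $\chi$, differentiate at fixed $\tau$. Now $v$ and all its derivatives are $O(\rho)$. Replacing $x$ by $x-\tau v$ therefore changes $\rho$ and its derivatives by $O((1+\tau)^A\rho)$. It changes $p$, $q$ and their derivatives by $O((1+\tau)^A\rho^2)$. So $(t-\tau,x-\tau v,v)$ is admissible with constants polynomial in $\tau$. Then (6) and (15) give (18).

Thus all derivatives of $F^\sharp$ are locally bounded near $\{v=0\}$. This set has codimension three, so $F^\sharp$ extends smoothly across it with the same bounds.

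Finally, in a boundary chart,

$$
j^\sharp(t,y)=\int_{w_\perp<0}F^\sharp\big(t,x(0,y),Ow\big)|w_\perp|\,dw .
$$

Varying $(t,y)$ at fixed $w$ gives a strictly admissible germ on the boundary. So (18) applies under the integral. ∎

## 5. A gain of regularity from $L^\infty$

Define the weak norm

$$
[f]=\sup\Big\{\Big|\int f\varphi\,dv\Big|:\ \|\varphi\|_\infty+\|\nabla\varphi\|_\infty\le1\Big\}.
$$

**Lemma 9.** *If $|f_1|_{40},|f_2|_{40}\lesssim1$, then*

$$
|Q^+(f_1,f_2)|_{20}\lesssim([f_1]\wedge[f_2])^\kappa,\qquad|\nu[f_1]|_{-2}\lesssim[f_1]^\kappa .
$$

*Proof.* Cut $B$ off smoothly to the region $N^{-1}\lesssim|u|,|\eta|\lesssim N$, and call the result $B_N$. The image of the measure $\delta(u\cdot\eta)\,du\,d\eta$ under $(u,\eta)\mapsto(|u|,|\eta|)$ is $8\pi^2|u||\eta|\,d|u|\,d|\eta|$. Also $|f_l(v+u)|\lesssim\langle v\rangle^{10}\langle u\rangle^{-10}$. Since $\gamma>-3$, the cutoff changes (7) by $O(\langle v\rangle^{20}N^{-\kappa})$.

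The remaining integral equals $(2\pi)^{-1}\int_{\mathbb R}J(\lambda)\,d\lambda$, where

$$
J(\lambda)=\iint e^{i\lambda u\cdot\eta}B_N(u,\eta)f_1(v+u)f_2(v+\eta)\,du\,d\eta .
$$

Expanding $B_N$ as a Fourier integral and applying Plancherel's theorem gives

$$
|J(\lambda)|\lesssim N^A\langle\lambda\rangle^{-3/2}\|f_1\|_{L^2}\|f_2\|_{L^2}.
$$

This bound also justifies the formula, first for continuous $f_l$ and then by density. The definition of the weak norm gives a second bound, $|J(\lambda)|\lesssim N^A\langle\lambda\rangle([f_1]\wedge[f_2])$. Splitting at $|\lambda|=N'\ge1$, we obtain

$$
|Q^+(f_1,f_2)(v)|\lesssim\langle v\rangle^{20}\Big(N^{-\kappa}+N^AN'^{-1/2}+N^AN'^2([f_1]\wedge[f_2])\Big).
$$

Optimize in $N$ and $N'$, and interpolate with (8) to recover the weight.

For $\nu$, the same cutoff of $|u|^\gamma$ gives the bound $\langle v\rangle^2(N^{-\kappa}+N^A[f_1])$. ∎

Fix $R,c_0,\kappa_0>0$. Let $\mathcal U$ be the set of complex pairs $(F,j)$ such that

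$$
\|F\|_{0,40}+\|j\|_\infty\le R,\qquad\operatorname{Re}\nu[F]\ge c_0\ \text{ for }|v|\le1 .
$$

Assume that $\langle v\rangle^{40}\mathcal D$ has $C^{\kappa_0}$ norm at most $R$. In the rest of this section, constants depend on $U$ and $\mathcal D$ only through $R,c_0,\kappa_0$.

The map $\Phi$ respects equality almost everywhere. We choose representatives for which the bounds defining $\mathcal U$ hold everywhere.

Write $X=(t,x)$, $F(X)=F(X,\cdot)$ and $L^1_1=L^1(\langle v\rangle dv)$. Define

$$
\mathbf d(F,\tilde F)=\sup_{t_0\in I}\int_{(t_0-1,t_0)\times\Omega}[F(X)-\tilde F(X)]\,dX .
$$

Fix a probability density $\varphi\in C_c^\infty((0,1)\times\Omega)$. For $0<\epsilon<1$, put

$$
F_\epsilon(t,x,v)=\int F\big(t-\epsilon t',(1-\epsilon)x+\epsilon x',v\big)\varphi(t',x')\,dt'dx' .
$$

If $(F,j)\in\mathcal U$, then $(F_\epsilon,j)\in\mathcal U$ and $[F_\epsilon(X)-F_\epsilon(X')]\lesssim\epsilon^{-1}|X-X'|$.

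**Lemma 10.** *If $(F,j)\in\mathcal U$, then $\mathbf d(F^\sharp,(F^\sharp)_\epsilon)\lesssim\epsilon^\kappa$.*

*Proof.* Both $F^\sharp$ and $(\partial_t+v\cdot\nabla_x)F^\sharp=S-\nu F^\sharp$ are $O(\langle v\rangle^{-20})$. Let $f$ be the restriction of $F^\sharp$ to the cylinder $(t_0-2,t_0)\times\Omega$, extended by zero. Multiply $f$ by $\mathbf 1_{|v|\le N}$ and by a smooth cutoff in $X$ that vanishes within $1/N$ of the boundary of the cylinder. The result $f_N$ satisfies

$$
\|f-f_N\|_{L^1}\lesssim N^{-1},\qquad\|f_N\|_{L^2}+\|(\partial_t+v\cdot\nabla_x)f_N\|_{L^2}\lesssim N .
$$

The averaging lemma [GLPS] states that, for velocities in a bounded set, these two $L^2$ norms control velocity averages in $H^{1/2}$. Rescaling $x$ and $v$ shows that the constant is polynomial in $N$. Thus

$$
\Big\|\int f_N\psi(v)\,dv\Big\|_{H^{1/2}(\mathbb R^4)}\lesssim N^A\|\psi\|_\infty .
$$

Let $\psi_N$ be a mollifier at scale $1/N$. Every function $\phi$ of $v$ satisfies $[\phi]\lesssim N^{-1}\|\phi\|_{L^1}+\|\phi*\psi_N\|_{L^1}$. Applying the averaging estimate to the translates of $\psi_N$ gives

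$$
\int_{\mathbb R^4}[f(X+Z)-f(X)]\,dX\lesssim N^{-1}+N^A|Z|^{1/2}.
$$

For a suitable $N$, the right side is $O(|Z|^\kappa)$. The kernel of $F\mapsto F_\epsilon$ is bounded by $C\epsilon^{-4}\mathbf 1_{|Z|\le C\epsilon}$, and the lemma follows. ∎

**Lemma 11.** *If $(F,j)$ and $(\tilde F,j)$ belong to $\mathcal U$, then*

$$
\sup_{X\in I\times\overline\Omega}\|F^\sharp(X)-\tilde F^\sharp(X)\|_{L^1_1}\lesssim\mathbf d(F,\tilde F)^\kappa .
$$

*Proof.* By Lemma 9, (14) and (15),

$$
|F^\sharp-\tilde F^\sharp|(t,x,v)\lesssim\langle v\rangle^{-10}\int_0^{t_b}e^{-c_0\tau}\big[(F-\tilde F)(t-\tau,x-\tau v)\big]^\kappa d\tau .
$$

Integrate against $\langle v\rangle\,dv$. The times $\tau\le\tau_0$ contribute $O(\tau_0)$. For $\tau>\tau_0$, change variables from $v$ to $x-\tau v$ and use Jensen's inequality. These times contribute $O(\tau_0^{-3}\mathbf d(F,\tilde F)^\kappa)$. Optimize in $\tau_0$. ∎

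**Lemma 12.** *Let $(F,j)\in\mathcal U$ satisfy $[F(X)-F(X')]\le L|X-X'|^{\kappa_1}$, with $L\ge1$ and $\kappa_1>0$. There is $\kappa>0$, independent of $L$, such that the following hold.*

(a) *If $\|j\|_{C^{\kappa_1}}\le L$, then*
$$\|F^\sharp\|_{C^\kappa(I\times\overline\Omega;L^1_1)}+\|F^\sharp\|_{\kappa,0}\lesssim L .$$

(b) *Without any regularity assumption on $j$, we have $\|j^\sharp\|_{C^\kappa}\lesssim L$.*

*Proof.* The operators $Q^+$ and $\nu$ commute with translations in $v$, and $[f(\cdot+u)-f]\le|u|\|f\|_{L^1}$. By Lemma 9, $S$ and $\nu$ are therefore Hölder continuous in $(X,v)$. Their local Hölder constants are $O(L\langle v\rangle^{-20})$ and $O(L\langle v\rangle^2)$ respectively.

(a) Put $\mu=e^{-c_0t_b}$. Compare (14) at two points $z,\tilde z$ with $|z-\tilde z|\le1$ and $t_b\le\tilde t_b$.

- On $[0,t_b]$, use the Hölder continuity of $S$ and $\nu$ together with (15).
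- The interval $[t_b,\tilde t_b]$ contributes $O(\langle v\rangle^{-10}(\mu-\tilde\mu))$, both in the integral and through the exponential in the boundary term.
- For the boundary values $g+Mj$, use their Hölder continuity and the inequalities $\tilde\mu(\tilde t_b-t_b)\lesssim\mu-\tilde\mu$ and $\tilde\mu|x_b-\tilde x_b|\lesssim|\mu-\tilde\mu|+|\mu x_b-\tilde\mu\tilde x_b|$.

Altogether,

$$
|F^\sharp(z)-F^\sharp(\tilde z)|\lesssim L\langle v\rangle^{-10}\big(|z-\tilde z|+|\mu-\tilde\mu|+|\mu x_b-\tilde\mu\tilde x_b|\big)^\kappa . \tag{19}
$$

By (17), $\mu$ and $\mu x_b$ are uniformly Lipschitz in box coordinates. This proves the bound on $\|F^\sharp\|_{\kappa,0}$.

Next fix $v$, and take $x,\tilde x\in\overline\Omega$ with $\ell_-\le\tilde\ell_-$. At $\lambda=\ell_-$, the function $\lambda\mapsto\rho(\tilde x-\lambda\omega)$ and its derivative are at most $C|x-\tilde x|$. It vanishes at $\tilde\ell_-$, so uniform concavity gives

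$$
0\le C|x-\tilde x|-c(\tilde\ell_--\ell_-)^2 .
$$

The bracket in (19) is therefore $O((1+|v|^{-1})|X-\tilde X|^{1/2})$. Integration in $v$ gives the other bound.

(b) The part of $j^\sharp$ that does not contain $j$ is covered by (a) with $j=0$. In the remaining part, at a point $x\in\partial\Omega$, change variables from $v$ to $(t',x')=(t-t_b,x_b)$. With $\tau=t-t'$ and $v=(x-x')/\tau$, this part becomes

$$
\int_{t'<t}\int_{\partial\Omega}\mathcal K\,j(t',x')\,dS(x')\,dt',\qquad
\mathcal K=e^{-\Lambda(\tau)}M(t',x',v)\frac{(v\cdot n(x))\,|v\cdot n(x')|}{\tau^3}. \tag{20}
$$

Cut $\mathcal K$ off smoothly to $N^{-1}\lesssim\tau\lesssim N$. The error is $O(1/N)$. For large $\tau$ this follows from (15). For small $\tau$ it follows, in the original variable $v$, from $v\cdot n(x)\lesssim|v|^2t_b$, a consequence of (16).

The truncated kernel is Hölder continuous in $(t,x)$ with constant $O(LN^A)$. So the values of (20) at $X$ and $X'$ differ by $O(N^{-1}+LN^A|X-X'|^\kappa)$. Take $N$ to be a small negative power of $|X-X'|$. ∎

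For pairs, write $\|U\|_{s,m}=\|F\|_{s,m}+\|j\|_{C^s}$.

**Proposition 13.** *Let $U^l=(F^l,j^l)=\Phi^l(U;\mathcal D)$, and suppose that $U^0,\dots,U^3\in\mathcal U$. Then*

$$
\|U^4\|_{\kappa,0}+\|F^4\|_{C^\kappa(I\times\overline\Omega;L^1_1)}\le C .
$$

*Proof.* Let $l\in\{1,2\}$. By Lemmas 10 and 11, $U^{l+1}$ differs from $\Phi(F^l_\epsilon,j^l)$ by $O(\epsilon^\kappa)$. This holds uniformly in $X$, in the $L^1_1$ norm for the first component and in absolute value for the flux. Lemma 12 applies to $(F^l_\epsilon,j^l)$ with $L\sim1/\epsilon$.

We use the following elementary fact. If, for every $\epsilon$, a function lies within $O(\epsilon^\kappa)$ of a function with $C^\kappa$ norm $O(1/\epsilon)$, then it is Hölder continuous with a smaller exponent.

For $l=1$, Lemma 12(b) then shows that $j^2$ is Hölder continuous. For $l=2$, Lemma 12(a) and (b) show that $X\mapsto F^3(X)\in L^1_1$ and $j^3$ are Hölder continuous. A final application of Lemma 12 to $U^3$ proves the claim. ∎

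## 6. Proofs of the main results

### Proof of Theorem 1

It suffices to treat $s_*<\infty$. Let $U_*=(F,j[F])$, so that $U_*=\Phi(U_*;\mathcal D)$.

By the construction in Lemma 4, there is a regular family $(\mathcal D_h)$ that converges to $\mathcal D$ at rate $h^{s'}$, for every $s'<s_*$, in every weighted supremum norm. The functions $\langle v\rangle^{40}\mathcal D$ and $\langle v\rangle^{40}\mathcal D_h$ are uniformly bounded in some $C^{\kappa_0}$.

*Step 1: the gain holds for differences.* Give complex pairs the norm $\|\cdot\|_{0,m}$, with $m\ge40$, and give data the corresponding weighted supremum norm. Consider the open set on which $\operatorname{Re}\nu[F]$ has a positive lower bound for $|v|\le1$.

On this set, (8) and (15) show that $\Phi$ is locally bounded with values in the space normed by $\|\cdot\|_{0,m-4}$. Formula (14) is holomorphic along complex lines. Hence $\Phi$ is holomorphic in $(U,\mathcal D)$, and in particular locally Lipschitz.

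By (N) and the fixed point property, there is a ball about $(U_*,\mathcal D)$, in the norms with weight $60$, on which the following hold for a suitable $R$:

- the iterates $U,\Phi(U),\Phi^2(U),\Phi^3(U)$ belong to $\mathcal U$;
- $\Phi^4$ is Lipschitz in $(U,\mathcal D)$ with values in the norm $\|\cdot\|_{0,0}$.

By Proposition 13, there is a fixed $\kappa>0$ such that $\|U_*\|_{\kappa,0}<\infty$ and $\|\Phi^4(U;\mathcal D_h)\|_{\kappa,0}\le C$, for all $U$ in this ball and all small $h$.

The point values and Hölder difference quotients of $\Phi^4(U;\mathcal D_h)$ are thus uniformly bounded holomorphic functions of $U$. On a smaller ball, Cauchy's estimate gives

$$
\|\Phi^4(U;\mathcal D_h)-\Phi^4(U';\mathcal D_h)\|_{\kappa,0}\lesssim\|U-U'\|_{0,60}. \tag{21}
$$

*Step 2: iteration.* Suppose $\|U_*\|_{s,0}<\infty$ for some $s>0$. Let $(U_h)$ be the regular approximation given by Lemma 4(a). Then $\Phi^4(U_h;\mathcal D_h)\to U_*$ uniformly. Its dyadic increments are $d_h+d_h'$, where

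$$
\begin{aligned}
d_h&=\Phi^4(U_{h/2};\mathcal D_h)-\Phi^4(U_h;\mathcal D_h),\\
d'_h&=\Phi^4(U_{h/2};\mathcal D_{h/2})-\Phi^4(U_{h/2};\mathcal D_h).
\end{aligned}
$$

Both families are regular by Proposition 8. By (21), $\|d_h\|_{\kappa,0}\lesssim h^{s'}$ for every $s'<s$. By the Lipschitz dependence on the data, $\|d_h'\|_{0,0}\lesssim h^{s'}$ for every $s'<s_*$. Lemma 4(b) now gives

$$
\|U_*\|_{s',0}<\infty\qquad\text{for all }s'<\min(s+\kappa,s_*).
$$

Since $\kappa$ does not depend on $s$, finitely many repetitions reach every exponent below $s_*$. Interpolation with the rapid decay of $F$ gives $\|U_*\|_{s,m}<\infty$ for all $m$ and all $s<s_*$. This proves the theorem. ∎

### Proof of Corollary 2

We verify (N). Since $Q^+(F,F)\ge0$, formula (14) gives

$$
F(x,v)\ge c\,(g+Mj)(x_b,v)\qquad\text{for }1\le|v|\le2 .
$$

A positive lower bound for $F$ on this shell implies (N). This settles the in-flow case. In the diffuse case it remains to bound $j$ from below.

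In (20), keep only the times with $|x-x'|/2\le\tau\le|x-x'|$. By (16), both normal velocities are then comparable to $|x-x'|$. So $\int\mathcal K\,dt'\ge c$, and

$$
j(x)\ge c\int_{\partial\Omega}j\,dS .
$$

If this integral vanished, $F$ would vanish on the outgoing boundary. Along each characteristic, $F\exp(\int\nu)$ is nonnegative and nondecreasing, so we would have $F\equiv0$. Hence $j\ge c>0$, and Theorem 1 applies.

In a boundary chart, a moment has the form $\int F\,\psi(Ow)\,dw$ with $\psi$ a polynomial. By (3), all its $y$-derivatives are bounded uniformly in $\rho$. By Proposition 13 and rapid decay, it is continuous up to $\rho=0$. Its boundary values are therefore smooth. ∎

### Proof of Corollary 3

By the bounds just proved, $F_s$ is smooth and Schwartz in $v$, locally in $\Omega$. Compute the formal time derivatives of $F-F_s$ at $t=0$ from the equation. Since $Q$ is local in $x$, they are all smooth, Schwartz in $v$, and supported in one compact subset of $\Omega$. By Borel's lemma they are the time derivatives at $t=0$ of a function $H(t,x,v)$ with the same properties.

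Extend $F$ to $t<0$ by $F_s+\chi(t/\epsilon)H$, where $0\le\chi\le1$ is a cutoff equal to 1 near 0. For small $\epsilon$ the extension satisfies (N). It solves (1) with a source $G$ that is supported in $t\le0$ and vanishes to infinite order at $t=0$. This source is of class $\infty$, so Theorem 1 applies. ∎
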